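\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\newtheorem{setup}[thm]{Setup}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[Pairs with psef logarithmic tangent bundle]
{On compact K\"ahler pairs with pseudo-effective logarithmic tangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
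In this paper, we establish the logarithmic version of the structure theorem
for compact K\"ahler manifolds with pseudo-effective tangent bundle.
Let $D$ be a simple normal crossing divisor on a compact K\"ahler manifold $X$
such that $T_X(-\log D)$ is pseudo-effective, for example nef.
We prove that a finite \'etale cover of $X\setminus D$ fibers smoothly
over a principal $(\C^*)^r$-bundle on a complex torus.
The fibers are simply connected and have rationally connected compactifications.
In particular, $\pi_1(X\setminus D)$ is virtually nilpotent of class at most two,
and this bound is attained.
When $X$ is rationally connected, the groups that occur are exactly
the finitely generated groups whose center has finite index.
\end{abstract}

\maketitle

\section{Introduction}

A compact K\"ahler manifold with semi-positive tangent bundle
is built from a complex torus and a rationally connected manifold.
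After the results of \cite{Mor79} on ample tangent bundles
and of \cite{Mok88} on non-negative bisectional curvature,
this was proved for nef tangent bundles in \cite{DPS94}
and for pseudo-effective tangent bundles in \cite{HIM22,MQ26}.
In all these cases, the fundamental group is virtually abelian.

In this paper, we study the same question for open manifolds.
A \emph{log smooth pair} $(X,D)$ consists of a connected complex manifold $X$
and a reduced simple normal crossing divisor $D$.
We impose positivity on the logarithmic tangent bundle $T_X(-\log D)$
in the following sense.

\begin{defn}[{\cite{HIM22}, \cite[Definition 2.1]{Mat23}}]\label{def-psef}
A vector bundle $\mathcal E$ on a compact K\"ahler manifold $(X,\omega)$
is \emph{pseudo-effective} if each $\Sym^m\mathcal E$ with $m\geq 1$ carries
a singular Hermitian metric $h_m$ with
$\sqrt{-1}\Theta_{h_m}\geq-\omega\otimes\mathrm{id}$.
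This means that $\log|u|^2_{h_m^\vee}$ is $\omega$-psh for every
non-zero local holomorphic section $u$ of the dual bundle.
\end{defn}

This notion does not depend on $\omega$.
It includes nef bundles and generically globally generated bundles.

The structure of $(X,D)$ is known under stronger assumptions.
Winkelmann \cite{Win04} treated trivial logarithmic tangent bundles,
and Brion \cite{Bri07} treated globally generated ones.
In both cases, a group acts transitively on $X\setminus D$.
For projective pairs, Druel and Lo Bianco \cite{DLB22} showed that numerical flatness
characterizes toric bundles over abelian varieties up to a finite \'etale cover;
see \cite{Iwa} for further results in this direction.

In general, one can apply \cite{HIM22,MQ26} to $X$ itself.
This says little about $X\setminus D$: when $X$ is rationally connected,
the resulting fibration is constant.
We thus arrive at the following problem which, as far as we know,
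has remained open even for nef logarithmic tangent bundles on projective manifolds.

\begin{prob}\label{prob-log}
Let $(X,D)$ be a log smooth compact K\"ahler pair
such that $T_X(-\log D)$ is pseudo-effective.
\begin{itemize}
\item[(1)] Does a finite \'etale cover of $X\setminus D$ admit a smooth fibration
that separates a flat base from positive fibers?
\item[(2)] What can be said about $\pi_1(X\setminus D)$?
\end{itemize}
\end{prob}

The answer cannot be the same as in the compact case.
Let $L$ be a line bundle of non-zero degree on an elliptic curve,
and let $D$ be the union of the two natural sections of $X=\PP(\OO\oplus L)$.
Then $T_X(-\log D)$ is an extension of $\OO_X$ by $\OO_X$, and hence is nef.
However, $\pi_1(X\setminus D)$ is a Heisenberg group, which is not virtually abelian.
Thus semi-tori do not suffice as bases in (1).

Question (2) is also related to the work of Cadorel, Deng, and Yamanoi \cite{CDY}.
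They conjectured that special quasi-projective manifolds
have virtually nilpotent fundamental groups,
and they proved this for the images of complex linear representations.
Here we are concerned with the whole group.

Our first main result answers (1), and shows that bundles of algebraic tori,
as in the example above, are the only bases needed.
By a \emph{log \'etale cover} we mean a surjective morphism
$\nu\colon(X',D')\to(X,D)$ of log smooth compact K\"ahler pairs with
$\nu^{-1}(D)=D'$ whose differential induces
$T_{X'}(-\log D')\cong\nu^*T_X(-\log D)$.
It restricts to a finite \'etale cover $X'\setminus D'\to X\setminus D$.

\begin{thm}\label{thm-str}
Let $(X,D)$ be a log smooth compact K\"ahler pair
such that $T_X(-\log D)$ is pseudo-effective.
Then, after replacing $(X,D)$ with a log \'etale cover, there exist
line bundles $L_1,\dots,L_r$ on a complex torus $A$ and a surjective morphism
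\[
\alpha\colon X\to Y:=\PP(\OO_A\oplus L_1)\times_A\cdots\times_A\PP(\OO_A\oplus L_r)
\]
with the properties below.
Here $Y^\circ=L_1^\times\times_A\cdots\times_AL_r^\times$ is the associated
principal $(\C^*)^r$-bundle, and $E:=Y\setminus Y^\circ$.
\begin{itemize}
\item[$(1)$] We have $\alpha^{-1}(E)\subset D$, and the differential
$T_X(-\log D)\to\alpha^*T_Y(-\log E)$ is surjective everywhere.
\item[$(2)$] The restriction $X\setminus D\to Y^\circ$ is a $C^\infty$-fiber bundle
with connected and simply connected fibers.
\item[$(3)$] For every $y\in Y^\circ$, the fiber $X_y$ is a rationally connected
projective manifold.
\item[$(4)$] For almost every $y\in Y^\circ$, the bundle $T_{X_y}(-\log D|_{X_y})$
is pseudo-effective. If $\dim X_y>0$, it is ample on a covering family
of rational curves in $X_y$.
\end{itemize}
\end{thm}

We allow $r=0$ and $\dim A=0$.
The answer to Problem \ref{prob-log} (2) follows.

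\begin{cor}\label{cor-pi}
Let $(X,D)$ be a log smooth compact K\"ahler pair
such that $T_X(-\log D)$ is pseudo-effective.
Then a finite-index subgroup of $\pi_1(X\setminus D)$ is a central extension
of $\Z^{2q}$ by $\Z^r$, where $q+r\leq\dim X$.
In particular, $\pi_1(X\setminus D)$ is virtually nilpotent of class at most two.
\end{cor}

The essential case is that of a rationally connected manifold $X$.
In this case, we determine all the groups that occur.

\begin{thm}\label{thm-rc}
For a group $G$, the following conditions are equivalent.
\begin{itemize}
\item[$(a)$] $G\cong\pi_1(X\setminus D)$ for a log smooth pair $(X,D)$ such that
$X$ is a rationally connected projective manifold and
$T_X(-\log D)$ is pseudo-effective.
\item[$(b)$] $G$ is finitely generated, and its center has finite index.
\end{itemize}
\end{thm}

We briefly describe the proofs.
Following Koll\'ar \cite{Kol00}, we choose a punctured rational curve that carries
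a finite-index subgroup of $\pi_1(X\setminus D)$.
Our main observation is that pseudo-effectivity allows this curve to sweep out
a dense subset of $X\setminus D$ while its punctured domain stays fixed.
Loops in the parameter space then commute with loops in the curve,
as in Gottlieb's theory of evaluation subgroups \cite{Got65}.
Once the fundamental group is under control, the fibration is defined by
monomials in the equations of $D$.
Its smoothness comes from the non-vanishing principle of \cite{DPS94},
in the form based on Lelong numbers that appears in \cite{HIM22,CDM,MZ}.
The case $D=0$ of Theorem \ref{thm-str} is used as an input.

The rational curves in Theorem \ref{thm-str} (4) may meet $D$ at many points.
We do not know the answer to the following question.

\begin{ques}
In Theorem \ref{thm-str}, can two general points of a general fiber
$X_y\setminus D$ be joined by an affine line in $X_y\setminus D$?
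\end{ques}

\section{Preliminary results}

This section gathers the known facts that we use.
We refer to \cite{PT18} for singular Hermitian metrics and to \cite{Kol96}
for rational curves.

Let $\mathcal E$ be pseudo-effective, and fix metrics $h_m$ as in
Definition \ref{def-psef}.
Each $h_m^\vee$ is a locally bounded field of semi-positive Hermitian forms,
defined at every point, and $\log\det h_m^\vee$ is locally quasi-psh.
Hence
\[
P(\mathcal E):=\bigcup_{m\geq1}\{\det h_m^\vee=0\}
\]
is a subset of $X$ of measure zero.

\begin{lem}\label{lem-basic}
Let $\mathcal E$ be a pseudo-effective vector bundle on a compact K\"ahler manifold $X$.
\begin{itemize}
\item[$(1)$] The exterior powers of $\mathcal E$ are pseudo-effective.
So is any vector bundle that receives a generically surjective morphism
from $\mathcal E$.
\item[$(2)$] Let $g\colon Z\to X$ be a morphism from a connected compact K\"ahler
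manifold with $g(Z)\not\subset P(\mathcal E)$.
Then $g^*\mathcal E$ is pseudo-effective. If $Z=\PP^1$, then it is nef.
\item[$(3)$] If $0\to\mathcal S\to\mathcal E\to\OO_X^{\oplus k}\to0$ is exact,
then $\mathcal S$ is pseudo-effective.
\end{itemize}
\end{lem}

\begin{proof}
For (1), see \cite[Propositions 2.4 and 2.5]{CDM}.
In (2), none of the functions $\log\det h_m^\vee\circ g$ is identically $-\infty$.
Thus the $g^*h_m$ are singular Hermitian metrics, with curvature bounded below by
$-g^*\omega$. On $\PP^1$, each line bundle summand of $g^*\mathcal E$
is pseudo-effective by (1), and so has non-negative degree.
Finally, (3) follows from (1) and the natural surjection
$\Lambda^{k+1}\mathcal E\to\mathcal S\otimes\det\OO_X^{\oplus k}$.
\end{proof}

We include the short proof of the next lemma, since it is used repeatedly.

\begin{lem}[{cf.~\cite[Proposition 1.16]{DPS94}, \cite{HIM22,MZ}}]\label{lem-zero}
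Let $\mathcal E$ be a pseudo-effective vector bundle on a connected compact
K\"ahler manifold $X$. Then a non-zero section of $\Lambda^k\mathcal E^\vee$
vanishes nowhere. In particular, linearly independent sections of $\mathcal E^\vee$
are linearly independent at every point.
\end{lem}

\begin{proof}
By Lemma \ref{lem-basic} (1), we may assume that $k=1$.
Suppose that a non-zero section $s$ vanishes at $x$.
The function $\log|s^m|^2_{h_m^\vee}$ is $\omega$-psh.
Since $h_m^\vee$ is locally bounded, this function is at most
$m\log|z-x|^2+O(1)$ near $x$.
For large $m$ this is impossible, because the Lelong numbers of $\omega$-psh
functions on $X$ are uniformly bounded.
\end{proof}

\begin{lem}\label{lem-cover}
Let $(X,D=\sum D_i)$ be a log smooth compact K\"ahler pair.
\begin{itemize}
\item[$(1)$] Every connected finite \'etale cover of $X\setminus D$
extends to a log \'etale cover of $(X,D)$.
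\item[$(2)$] Given finitely many divisors $B_j$ supported on $D$, there is a
log \'etale cover $\nu$, isomorphic over $X\setminus D$, such that the
positive and negative parts of each $\nu^*B_j$ are disjoint.
\item[$(3)$] Pseudo-effectivity of the logarithmic tangent bundle
is preserved by log \'etale covers.
\end{itemize}
\end{lem}

\begin{proof}
By the Grauert--Remmert extension theorem, the cover in (1) extends to a
finite morphism $\overline X\to X$ from a normal space.
The local fundamental groups of $X\setminus D$ are abelian,
so this morphism is locally toric.
A regular projective subdivision of the cone complex of $\overline X$
gives a toroidal resolution $X'\to\overline X$ (see \cite[Chapter II]{KKMS73}).

For (2), each $B_j$ defines a function on the cone complex of $(X,D)$
that is linear on every cone. We take a regular projective subdivision
on whose cones none of these functions changes sign.

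In both cases, $X'\to X$ is locally given by monomials with an invertible
exponent matrix over $\mathbb Q$, so it identifies the logarithmic tangent bundles.
It is also projective, so $X'$ is K\"ahler.
Assertion (3) follows from Lemma \ref{lem-basic} (2).
\end{proof}

\begin{lem}\label{lem-subm}
Let $(X,D)$ be a log smooth pair, not necessarily compact.
Let $f\colon X\to S$ be a proper morphism to a connected complex manifold
such that $T_X(-\log D)\to f^*T_S$ is surjective.
Then $f$ is a surjective submersion on $X$ and on every stratum of $D$,
and $(X,D)\to S$ is a $C^\infty$-fiber bundle of pairs.
For each fiber $F$, there is an exact sequence
\[
0\to T_F(-\log D|_F)\to T_X(-\log D)|_F\to\OO_F^{\oplus\dim S}\to0.
\]
\end{lem}

\begin{proof}
The image of $T_X(-\log D)$ in the tangent space at a point $x$ is the tangent
space of the smallest stratum through $x$. Hence $f$ is a submersion on each
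stratum, which gives the exact sequence. Surjectivity follows from properness.
By a partition of unity, vector fields on $S$ lift to smooth sections of
$T_X(-\log D)$. The flows of these lifts preserve $D$ and give local trivializations.
\end{proof}

We finally state the two results on pseudo-effective bundles on which we rely.

\begin{thm}[{\cite{HIM22}; see also \cite{HP19} and \cite[Theorem 1.1]{CDM}}]
\label{thm-flat}
Let $\mathcal E$ be a pseudo-effective vector bundle on a projective manifold,
and let $\mathcal K\subset\mathcal E^\vee$ be a saturated subsheaf
with $c_1(\mathcal K)=0$.
Then $\mathcal K$ is locally free and numerically flat.
\end{thm}

This is the flatness criterion of the cited papers, applied to the
pseudo-effective reflexive sheaf $\mathcal K^\vee$.
If the manifold is rationally connected, then $\mathcal K$ is trivial by
\cite[Theorem 1.18]{DPS94}, because $\pi_1$ and $H^1(\OO)$ vanish.

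\begin{thm}[{\cite{HIM22,MQ26}}]\label{thm-compact}
Let $X$ be a compact K\"ahler manifold with pseudo-effective tangent bundle.
Then a finite \'etale cover of $X$ admits a smooth morphism onto a complex torus
whose fibers are rationally connected projective manifolds.
\end{thm}

\section{Proof of Main Results}

We first treat rationally connected manifolds and prove Theorem \ref{thm-rc}.
We then apply the result to the fibers in Theorem \ref{thm-compact}.
We will use the fact that a dominant morphism of smooth connected algebraic
varieties has finite-index image on fundamental groups (see \cite[2.10]{Kol95}).

\begin{setup}\label{set-rc}
Let $(X,D=\sum D_i)$ be a log smooth pair such that $X$ is a rationally connected
projective manifold of positive dimension. Put $U:=X\setminus D$.
Assume that there is a point $x\in U$ such that $g^*T_X(-\log D)$ is nef
for every morphism $g\colon\PP^1\to X$ with $g(0)=x$.
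\end{setup}

\begin{rem}\label{rem-setup}
If $T_X(-\log D)$ is pseudo-effective, then every point of $U$ outside
$P(T_X(-\log D))$ has this property by Lemma \ref{lem-basic} (2).
\end{rem}

\begin{prop}\label{prop-ab}
Under Setup \ref{set-rc}, the group $\pi_1(U,x)$ is virtually abelian.
\end{prop}

\begin{proof}
We construct two finite-index subgroups that commute with each other.

The first one is obtained as in \cite{Kol00}.
Since $X$ is rationally connected, there is a smooth connected variety $W$
parametrizing morphisms $g\colon\PP^1\to X$ with $g(0)=x$
such that the evaluation map $W\times\PP^1\to X$ is dominant. Put
\[
V:=\{(g,t)\in W\times\PP^1\mid g(t)\in U\}.
\]
The complement of $V$, with its reduced structure, is finite over $W$.
After shrinking $W$, it is \'etale over $W$, so that $V\to W$
is a topological fiber bundle.
Fix $g_0\in W$, and let $C:=g_0^{-1}(U)$ be the fiber over $g_0$.
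The group $\pi_1(V)$ is generated by $\pi_1(C)$ and the fundamental group
of the section $W\times\{0\}$. The dominant morphism $V\to U$ contracts
this section to $x$. Therefore
\[
H_1:=\operatorname{Im}\bigl(g_{0*}\colon\pi_1(C,0)\to\pi_1(U,x)\bigr)
\]
has finite index.

For the second one, consider the locally closed subscheme of $\Hom(\PP^1,X)$
defined by the conditions $g(\PP^1)\not\subset D$ and
\[
g^*D_i=g_0^*D_i\quad\text{as divisors on $\PP^1$, for all $i$}.
\]
If $z_i$ is a local equation of $D_i$, the condition says that
$z_i\circ g$ is a unit multiple of $z_i\circ g_0$.
Hence the tangent space at $g_0$ is $H^0(\PP^1,g_0^*T_X(-\log D))$, and the
obstructions lie in $H^1(\PP^1,g_0^*T_X(-\log D))$ (cf.~\cite[Section 5]{KM99}).
The bundle $g_0^*T_X(-\log D)$ is nef, so it is globally generated and its $H^1$
vanishes. It follows that $g_0$ has a smooth connected Zariski open neighborhood
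$M$ in this scheme, and that the map $M\to U$, $g\mapsto g(0)$,
is a submersion at $g_0$. Therefore
\[
H_2:=\operatorname{Im}\bigl(\pi_1(M,g_0)\to\pi_1(U,x)\bigr)
\]
also has finite index.

Every $g\in M$ maps the same curve $C$ into $U$.
We thus obtain a morphism $M\times C\to U$, and hence a homomorphism
\[
\pi_1(M,g_0)\times\pi_1(C,0)\to\pi_1(U,x)
\]
that maps the two factors onto $H_2$ and $H_1$.
Consequently, $H_1$ and $H_2$ commute, and $H_1\cap H_2$ is an abelian subgroup
of finite index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rc}]
Assume (a). The group $G$ is finitely generated, since $U=X\setminus D$
is quasi-projective. By Proposition \ref{prop-ab} and Remark \ref{rem-setup},
it has a normal free abelian subgroup $G_0$ of finite index.
We show that $G_0$ is central.

Let $U'\to U$ be the corresponding Galois cover, with group $\Gamma=G/G_0$.
Let $X'\to\overline X\to X$ be as in the proof of Lemma \ref{lem-cover}.
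Then $\Gamma$ acts on $\overline X$. It also acts on
\[
H:=H^0(X',\Omega^1_{X'}(\log D')),
\]
because $H$ is the space of sections of the pull-back of $\Omega^1_X(\log D)$
to $\overline X$.
Since $X$ is simply connected, $\Gamma$ is generated by the inertia groups
of the prime divisors of $\overline X$ lying over $D$.

Let $\gamma$ belong to one of these inertia groups.
Near a general point of the divisor, $X'\to\overline X$ is an isomorphism.
There are coordinates $(w,z_2,\dots,z_n)$ in which $D'=\{w=0\}$ and
$\gamma(w,z)=(\zeta w,z)$ for a root of unity $\zeta$.
For $\eta\in H$, write
\[
\eta=a(w,z)\frac{dw}{w}+\sum_jb_j(w,z)\,dz_j.
\]
All the coefficients of $\gamma^*\eta-\eta$ in this frame vanish along $w=0$.
Since $T_{X'}(-\log D')$ is pseudo-effective, Lemma \ref{lem-zero} gives
$\gamma^*\eta=\eta$. Thus $\Gamma$ acts trivially on $H$.
By \cite{Del71}, we have $H^1(U',\C)=H+\overline H$.
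Hence $\Gamma$ acts trivially on $H^1(U',\C)=\Hom(G_0,\C)$.
This means that $G_0$ is central, which proves (b).

Conversely, assume (b). Choose a central free abelian subgroup $Z\subset G$
of finite index, and put $\Gamma:=G/Z$.
The transfer $G\to Z$, divided by $|\Gamma|$, gives a homomorphism
$\tau\colon G\to Z\otimes\C$ extending the inclusion of $Z$.
Choose an embedding $\Gamma\subset\mathrm{SL}_m(\C)$.
Together with $\tau$, it embeds $G$ as a discrete subgroup of the simply connected
group $(Z\otimes\C)\times\mathrm{SL}_m(\C)$. The quotient
\[
U:=\bigl((Z\otimes\C)\times\mathrm{SL}_m(\C)\bigr)/G
=\bigl((Z\otimes\C^*)\times\mathrm{SL}_m(\C)\bigr)/\Gamma
\]
has fundamental group $G$ and is homogeneous under a connected linear
algebraic group. Take an equivariant projective log smooth compactification
$(X,D)$ of $U$. Then $X$ is unirational, and hence rationally connected.
The vector fields of the action generate $T_X(-\log D)$ over $U$,
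so this bundle is pseudo-effective.
\end{proof}

The next proposition will give the rational curves in Theorem \ref{thm-str} (4).
Its proof combines Theorem \ref{thm-flat} with a gluing argument
of the kind used in \cite{She10} for the tangent bundle.

\begin{prop}\label{prop-ample}
Let $\mathcal E$ be a non-zero pseudo-effective vector bundle on a rationally
connected projective manifold $X$ with $H^0(X,\mathcal E^\vee)=0$.
Then $g^*\mathcal E$ is ample for some very free rational curve
$g\colon\PP^1\to X$, and hence for all general deformations of $g$.
\end{prop}

\begin{proof}
Call a morphism $g\colon\PP^1\to X$ \emph{good} if $g^*T_X$ is ample and
$g^*\mathcal E$ is nef. This is an open condition.
The deformations of a very free curve cover an open set,
so Lemma \ref{lem-basic} (2) shows that its general deformations are good.
For a good $g$ and a point $t\in\PP^1$, the evaluation map
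\[
H^0(\PP^1,g^*\mathcal E^\vee)\to\mathcal E^\vee_{g(t)}
\]
is injective. Denote its image by $K(g,t)$ and its rank by $a(g)$.
Let $a$ be the minimum of $a(g)$, and call a good $g$ \emph{minimal} if $a(g)=a$.
We have to show that $a=0$.

Suppose that $g$ is minimal, $g'$ is good, and $g(t)=g'(t')$.
The nodal curve obtained by gluing $t$ to $t'$ has a smoothing $g''$ that is good
(see \cite[II.7]{Kol96}). By semicontinuity,
\[
a\leq a(g'')\leq\dim\bigl(K(g,t)\cap K(g',t')\bigr)\leq a.
\]
Thus $g''$ is minimal and $K(g,t)\subset K(g',t')$.
In particular, for minimal $g$, the space $K(g,t)$ depends only on the point $g(t)$.

The minimal morphisms form an open subset $W\subset\Hom(\PP^1,X)$,
and the evaluation map $W\times\PP^1\to X$ is smooth. Let $X_0$ be its image.
The spaces $K(g,t)$ form a subbundle of the pull-back of $\mathcal E^\vee$,
which therefore descends to a subbundle of $\mathcal E^\vee|_{X_0}$.
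Let $\mathcal K\subset\mathcal E^\vee$ be its saturated extension to $X$.
It has rank $a$ and is trivial on every minimal curve.

A general deformation $g'$ of any very free curve is good and meets $X_0$.
Hence it meets a minimal curve $g$, and the smoothing $g''$ above gives
\[
c_1(\mathcal K)\cdot g'=c_1(\mathcal K)\cdot g''-c_1(\mathcal K)\cdot g=0.
\]
The classes of very free curves span $N_1(X)$. Indeed, the classes of rational
curves do, and any rational curve can be smoothed to a very free one after
attaching suitable very free curves (see \cite[IV.3.13 and II.7]{Kol96}).
Therefore $c_1(\mathcal K)=0$, and $\mathcal K$ is trivial by
Theorem \ref{thm-flat}. Since $H^0(X,\mathcal E^\vee)=0$, we conclude that $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-str}]
Put $U:=X\setminus D$. We begin by choosing the cover.

\begin{claim}\label{claim-red}
After replacing $(X,D)$ with a log \'etale cover, there is a morphism
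$f\colon X\to A$ onto a complex torus with the following properties.
\begin{itemize}
\item[(i)] The map $T_X(-\log D)\to f^*T_A$ is surjective, and the fibers $F$
of $f$ are rationally connected projective manifolds.
\item[(ii)] The group $\pi_1(U\cap F)$ is free abelian.
\item[(iii)] For each component $D_i$ of $D$, the intersection $D_i\cap F$
is connected.
\end{itemize}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-red}]
The morphism $T_X(-\log D)\to T_X$ is generically surjective,
so $T_X$ is pseudo-effective. After a finite \'etale cover,
Theorem \ref{thm-compact} gives $f\colon X\to A$.
A basis of $H^0(A,\Omega_A^1)$ pulls back to linearly independent sections of
$\Omega^1_X(\log D)$. By Lemma \ref{lem-zero}, they are independent at every point.
This proves (i).

By Lemma \ref{lem-subm}, the map $U\to A$ is a fiber bundle.
Since $\pi_2(A)=0$, we have an exact sequence
\begin{equation}\label{eq-pi}
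1\to\pi_1(U\cap F)\to\pi_1(U)\to\pi_1(A)\to1.
\end{equation}
Choose a fiber $F$ not contained in $P(T_X(-\log D))$.
Then $T_F(-\log D|_F)$ is pseudo-effective by Lemma \ref{lem-basic} (2) and (3).
By Theorem \ref{thm-rc}, the center of $\pi_1(U\cap F)$ has finite index.
It follows from \eqref{eq-pi} that $\pi_1(U)$ is virtually polycyclic,
so it has a torsion-free subgroup of finite index (see \cite[Chapter 1]{Seg83}).

By Lemma \ref{lem-cover}, we may therefore assume that $\pi_1(U)$ is torsion-free.
We now repeat the preceding two paragraphs for the new pair.
The additional \'etale cover keeps $\pi_1(U)$ torsion-free.
Thus $\pi_1(U\cap F)$ is a finitely generated torsion-free group whose center has
finite index. By Schur's theorem, its commutator subgroup is finite, and hence trivial.
This proves (ii).

Each $D_i\to A$ is a proper submersion, so its Stein factorization is \'etale over $A$.
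A finite \'etale base change that splits these finitely many covers gives (iii),
and it preserves (i) and (ii).
\end{proof}

We next construct $\alpha$. Let $I$ be the set of components of $D$.
Since $H^1(F,\Z)=0$, property (iii) gives the exact Gysin sequence
\[
0\to H^1(U\cap F,\Z)\to\Z^I\to H^2(F,\Z).
\]
Here the first map takes residues, and the second sends $(b_i)$ to
$\sum b_i[D_i\cap F]$. Choose a basis $b^1,\dots,b^r$ of the kernel of the second map,
and set $B_j:=\sum_ib^j_iD_i$.
The line bundle $\OO_X(B_j)$ has vanishing first Chern class on every fiber.
As $H^1(F,\OO_F)=0$, it is trivial on every fiber.
By Grauert's theorem, $\OO_X(B_j)\cong f^*L_j$ for a line bundle $L_j$ on $A$.

Let $s_j$ be the meromorphic section of $f^*L_j$ with divisor $B_j$.
These sections define a morphism over $A$,
\[
\alpha=(s_1,\dots,s_r)\colon U\to Y^\circ.
\]
By the choice of the $b^j$, its restriction $U\cap F\to(\C^*)^r$ induces an
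isomorphism on $H^1(\,\cdot\,,\Z)$. By (ii), it induces an isomorphism on
fundamental groups. Comparing \eqref{eq-pi} with the corresponding sequence
for $Y^\circ\to A$, we obtain
\begin{equation}\label{eq-iso}
\alpha_*\colon\pi_1(U)\xrightarrow{\ \cong\ }\pi_1(Y^\circ).
\end{equation}

Take a fiber $F$ for which $T_F(-\log D|_F)$ is pseudo-effective.
The forms $d\log(s_j|_F)$ have linearly independent residues,
so they are independent at every point of $F$ by Lemma \ref{lem-zero}.
Since $f$ is a submersion, $\alpha$ is a submersion along $U\cap F$.

By Lemma \ref{lem-cover} (2), after a log \'etale cover that does not change $U$,
each $s_j$ has disjoint zeros and poles. Then $\alpha$ extends to a morphism
$X\to Y$ with $\alpha^{-1}(E)\subset D$. This morphism is surjective,
because it is proper and is a submersion at some point.

Let $z_1,\dots,z_q$ be linear coordinates on $A$, and let $t_j$ be a local fiber
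coordinate on $L_j$. The form
\[
\Theta:=dz_1\wedge\cdots\wedge dz_q\wedge
\frac{dt_1}{t_1}\wedge\cdots\wedge\frac{dt_r}{t_r}
\]
does not depend on the choice of the $t_j$, and it generates $\Omega_Y^{q+r}(\log E)$.
Its pull-back is a non-zero section of $\Omega_X^{q+r}(\log D)$.
By Lemma \ref{lem-zero}, it vanishes nowhere. This proves (1).

We now apply Lemma \ref{lem-subm} to the proper morphism
$\alpha^{-1}(Y^\circ)\to Y^\circ$. It shows that $U\to Y^\circ$
is a $C^\infty$-fiber bundle. The manifold $Y^\circ$ is aspherical,
so the homotopy exact sequence and \eqref{eq-iso} show that the fibers are
connected and simply connected. This proves (2).
In particular, for $y\in Y^\circ$, the compact fiber $X_y$ is also connected and
simply connected. It is projective, since it is projective over a fiber of $f$.

By Fubini's theorem, almost every $X_y$ is not contained in $P(T_X(-\log D))$.
For such $y$, the bundle $T_{X_y}(-\log D|_{X_y})$ is pseudo-effective
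by Lemmas \ref{lem-basic} and \ref{lem-subm}, and hence so is $T_{X_y}$.
Since $X_y$ is simply connected, Theorem \ref{thm-compact} shows that it is
rationally connected. Rational connectedness is invariant under smooth deformations
(see \cite[IV.3.11]{Kol96}), which proves (3).

Finally, $H^0(X_y,\Omega^1_{X_y}(\log D|_{X_y}))$ injects into
$H^1(X_y\setminus D,\C)=0$ by \cite{Del71}.
Proposition \ref{prop-ample} then gives (4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-pi}]
By \eqref{eq-iso}, the group $\pi_1(Y^\circ)$ is a finite-index subgroup of the
fundamental group of the original complement.
Since $Y^\circ\to A$ is a principal $(\C^*)^r$-bundle, this group is a central
extension of $\pi_1(A)=\Z^{2q}$ by $\Z^r$.
Moreover, $q+r=\dim Y\leq\dim X$.
\end{proof}

\begin{rem}
The base and the cover in Theorem \ref{thm-str} cannot be simplified.
Every pair $(Y,E)$ of the stated form occurs, because $T_Y(-\log E)$ is an extension
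of trivial bundles and is therefore nef.
Also, the cover cannot in general be chosen \'etale over $X$:
by Theorem \ref{thm-rc}, every finite group occurs as $\pi_1(X\setminus D)$
with $X$ simply connected.
\end{rem}

\end{document}
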